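\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem*{mainteo}{Main Theorem}
\newtheorem*{mainteoformal}{Main Theorem (Precise Statement)}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{quest}{Question}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}
\newtheorem{assumption}[teo]{\bf Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\hS}{\hat S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title[Invariant surfaces of toral automorphisms]{Invariant surfaces of higher genus for hyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

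\begin{document}

\begin{abstract}
Every closed orientable surface of genus at least two occurs as an invariant set of a hyperbolic automorphism of the $4$-torus. This answers the question of Smale and Hirsch on whether invariant topological manifolds must be subtori. The surface can be chosen locally flat and bi-H\"older with exponent arbitrarily close to one, and the automorphism can be chosen with all powers irreducible. In every genus $g\ge2$ we also find pseudo-Anosov maps whose Franks map to $\T^{2g}$ is an embedding.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Invariant manifolds of toral automorphisms}

A hyperbolic automorphism of $\T^d$ has many compact invariant sets. Their topological dimension is never $d-1$, by a result of Hirsch and Williams \cite{Hirsch}, but it takes every smaller value \cite{Hancock,Przytycki}. A little regularity, on the other hand, forces algebraic structure. Franks \cite{FranksInv} showed that a compact invariant set containing a $C^2$ arc contains a translate of a non-trivial subtorus invariant under some iterate, and Ma\~n\'e \cite{Mane} extended this to rectifiable arcs. See also \cite{Zeghib}.

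These results do not decide which \emph{topological} manifolds can be invariant sets. We show that tori are not the only ones.

\begin{mainteo}
For every $g\ge2$, some hyperbolic automorphism of $\T^4$ has an invariant set homeomorphic to the closed orientable surface of genus $g$.
\end{mainteo}

By the result of Hirsch and Williams, four is the smallest possible ambient dimension. The examples are explicit. For instance, the automorphism
\begin{equation}\label{eq:matrix}
\begin{pmatrix}
0&0&1&0\\ 0&0&0&1\\ 1&0&-5&-11\\ 0&1&-5&6
\end{pmatrix}
\end{equation}
preserves a surface of genus two.

The strategy resembles one in the classification by Hammerlindl and Potrie of partially hyperbolic diffeomorphisms on three-dimensional solvmanifolds \cite[Sections 5 and 6]{HP}. They work on a cover and match each dynamically defined leaf with the leaf of an algebraic model lying at bounded distance from it. Their central step is that this matching is injective, because two leaves with the same model leaf leave too little room for the exponential expansion between them. Comparison at bounded distance itself goes back to Franks \cite{Franks}.

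We make such a comparison with a model of \emph{larger dimension} than the system, so that injectivity gives an embedding instead of a classification. Where \cite{HP} uses a volume estimate, we use a direct estimate on pairs of orbits, which comes from two features of the construction:
\begin{itemize}
\item[(i)] The surface lies in a product of two periodic graphs, and the dynamics slides one coordinate along a zigzag path chosen by the other.
\item[(ii)] The displacement produced by this sliding determines the other coordinate, with a small Lipschitz constant. This remains true at the vertices, where the dynamics is singular.
\end{itemize}

\subsection{Definitions, earlier work and precise statements}

An automorphism $A$ of $\T^d$ is \emph{hyperbolic} if it has no eigenvalue of modulus one. It is \emph{totally irreducible} if the characteristic polynomial of $A^m$ is irreducible over $\Q$ for all $m\ge1$. In that case no iterate preserves a proper subtorus of positive dimension. The following question is due to Smale and was studied by Hirsch \cite{Hirsch}; see also \cite{Band}.

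\begin{quest}[Smale, Hirsch (1970)]
Let $\Sigma$ be a compact connected invariant set of a hyperbolic toral automorphism. If $\Sigma$ is a topological manifold, must it be a translate of a subtorus?
\end{quest}

The dynamics on $\Sigma$ is expansive. Lewowicz \cite{Lew} and Hiraide \cite{Hiraide} proved that an expansive homeomorphism of a closed orientable surface of genus $g\ge2$ is conjugate to a pseudo-Anosov map. For such surfaces the problem is therefore to embed a pseudo-Anosov map in a toral automorphism.

There is a natural candidate for the embedding. Suppose that a homeomorphism $f$ of such a surface $S$ acts on $H_1(S;\Z)\cong\Z^{2g}$ by a hyperbolic matrix $A$. Then there is a continuous map $\phi:S\to\T^{2g}$, unique up to translation, which induces the identity on first homology and satisfies $\phi f=A\phi$ \cite{Franks}. We call it the \emph{Franks map}.

For pseudo-Anosov maps with orientable foliations, Fathi \cite{Fathi} proved that $\phi$ is locally injective away from the singularities, and Barge and Kwapisz \cite{BK} proved that it is almost everywhere one-to-one. However, Band \cite{Band} found a class of such maps for which $\phi$ is never locally injective at the singularities. We know of no earlier example with $g\ge2$ in which $\phi$ was shown to be injective.

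\begin{teoA}
For every $g\ge2$ there is a pseudo-Anosov map of the closed orientable surface of genus $g$ whose action on homology is hyperbolic and whose Franks map is an embedding into $\T^{2g}$. If $g$ is odd, it can be chosen with orientable invariant foliations.
\end{teoA}

A surface $\Sigma\subset\T^4$ is \emph{locally flat} if near each of its points the pair $(\T^4,\Sigma)$ is homeomorphic to $(\R^4,\R^2)$. An embedding is \emph{$\theta$-bi-H\"older} if both it and its inverse are H\"older with exponent $\theta$.

\begin{mainteoformal}
Let $g\ge2$ and $0<\theta<1$. There are a totally irreducible hyperbolic automorphism $A$ of $\T^4$ and a $\theta$-bi-H\"older embedding of the smooth closed orientable surface of genus $g$ into $\T^4$ whose image $\Sigma$ is locally flat and satisfies $A(\Sigma)=\Sigma$.
\end{mainteoformal}

In particular, the Hausdorff dimension of $\Sigma$ is at most $2/\theta$. The range of exponents is optimal, since by Ma\~n\'e's theorem $\Sigma$ contains no rectifiable arc.

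Products and suspensions give further examples. Recall that the suspension of $A$ is the vertical flow on the solvmanifold $\T^d\times\R/((x,t+1)\sim(Ax,t))$.

\begin{teoB}
For every $d\ge4$, some hyperbolic automorphism of $\T^{d+2}$ preserves a closed topological $d$-manifold whose fundamental group is not virtually solvable. Some suspension Anosov flow on a five-dimensional solvmanifold has an invariant set homeomorphic to a closed hyperbolic $3$-manifold.
\end{teoB}

We do not decide whether toral automorphisms can preserve non-orientable surfaces, or $3$-manifolds other than tori.

Several ingredients are classical. The squares of our maps are products of two multitwists, as in the constructions of Thurston \cite{Thurston} and Penner \cite{Penner}. That surfaces of higher genus embed in products of two graphs was observed by W.~Kuperberg; see \cite{KKS}. Obtaining hyperbolicity from a second order recurrence with a large middle coefficient is the idea behind the anti-integrable limit \cite{AA}.

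\subsection{Steps of the proof and plan of the paper}

For $g\ge2$ and a vector $\bn=(n_0,\dots,n_g)$ of positive integers, we construct a polyhedral closed orientable surface $S$ of genus $g$ and a homeomorphism $f_\bn$ of $S$. Let $A_\bn$ be its action on $H_1(S;\Z)$, and put $N=\min_j n_j$. The theorems follow from five statements about this family.

\begin{prop}\label{p:embed}
If $N\ge g+3$, then $A_\bn$ is hyperbolic and the Franks map $\phi_\bn:S\to\T^{2g}$ is injective.
\end{prop}

\begin{prop}\label{p:holder}
Fix $g\ge2$ and $0<\theta<1$. If $N$ is large enough and $\max_j n_j\le 2N$, then $\phi_\bn$ is $\theta$-bi-H\"older.
\end{prop}

\begin{prop}\label{p:flat}
If $g=2$ and $N$ is large enough, then $\phi_\bn(S)$ is locally flat.
\end{prop}

\begin{prop}\label{p:irred}
If $g=2$ and $\bn=(N,N,N+1)$ with $N$ odd, then $A_\bn$ is totally irreducible. For $N=5$ it is given by the matrix \eqref{eq:matrix}.
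\end{prop}

\begin{prop}\label{p:orient}
If $g$ is odd and $\bn=(N,\dots,N)$, then $f_\bn^2$ is pseudo-Anosov with orientable invariant foliations.
\end{prop}

Section \ref{s:reduction} derives the theorems from these propositions. Section \ref{s:franks} recalls the Franks map, and Section \ref{s:model} defines $S$, $f_\bn$ and $A_\bn$. Section \ref{s:compare} contains the main estimate and the proof of Proposition \ref{p:embed}. Sections \ref{s:franks}--\ref{s:compare} are all that is needed to answer the question of Smale and Hirsch. Propositions \ref{p:holder} and \ref{p:flat} are proved in Sections \ref{s:holder} and \ref{s:flat}. The two appendices contain the computations for Propositions \ref{p:irred} and \ref{p:orient}.

\section{Reduction to one family of maps}\label{s:reduction}

\begin{proof}[Proof of Theorem A]
Take $\bn=(N,\dots,N)$ with $N\ge g+3$. The map $\phi_\bn$ is also the Franks map of the orientation preserving homeomorphism $f_\bn^2$, and it is an embedding by Proposition \ref{p:embed}. Hence $f_\bn^2$ is expansive, and so it is conjugate to a pseudo-Anosov map \cite{Lew,Hiraide}. For odd $g$, apply Proposition \ref{p:orient}.
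\end{proof}

\begin{proof}[Proof of the Main Theorem]
For genus two, take $\bn=(N,N,N+1)$ with $N$ large and odd, and apply Propositions \ref{p:embed}--\ref{p:irred}. A polyhedral surface is bi-Lipschitz equivalent to a smooth one, so $\Sigma_2=\phi_\bn(S)$ has all the required properties.

For general $g$, choose a subgroup $\Gamma<\Z^4$ of index $g-1$. There are finitely many subgroups of this index, so some power $A_\bn^m$ preserves $\Gamma$. It induces a totally irreducible hyperbolic automorphism of the torus $\R^4/\Gamma$. The preimage $\Sigma$ of $\Sigma_2$ in this torus is invariant. It is connected because $\pi_1(\Sigma_2)\to\Z^4$ is onto. Its Euler characteristic is $-2(g-1)$, so it has genus $g$. Local flatness and the H\"older estimates pass to finite covers.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $A$ and $\Sigma$ be as in the Main Theorem. If $B$ is a hyperbolic automorphism of $\T^{d-2}$, then $A\times B$ preserves $\Sigma\times\T^{d-2}$. The suspension of $A^2$ preserves the mapping torus of $A^2|_\Sigma$. This map is conjugate to a pseudo-Anosov map, so its mapping torus is a hyperbolic $3$-manifold by Thurston's theorem \cite{Otal}.
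\end{proof}

\section{The Franks map}\label{s:franks}

We use the theorem of Franks in the following form, and include its short proof.

\begin{lemma}[Franks \cite{Franks}]\label{l:franks}
Let $\Gamma$ be a lattice in a real vector space $W$, and let $A$ be a hyperbolic linear map with $A\Gamma=\Gamma$. Suppose that $\Gamma$ acts on a space $X$ with compact quotient, that $\iota:X\to W$ is continuous and equivariant, and that $F$ is a homeomorphism of $X$ with
\[
F(u+\gamma)=F(u)+A\gamma\qquad(u\in X,\ \gamma\in\Gamma).
\]
Then there is a unique continuous equivariant map $\Phi:X\to W$ such that $\Phi F=A\Phi$. The difference $\Phi-\iota$ is bounded.
\end{lemma}

\begin{proof}
The function $\xi=\iota F-A\iota$ is $\Gamma$-periodic, hence bounded. Write $\xi=\xi^s+\xi^u$ according to the splitting $W=E^s\oplus E^u$ of $A$, and set
\[
\Phi=\iota+\sum_{q\ge0}A^{-q-1}\xi^u F^q-\sum_{q\ge1}A^{q-1}\xi^sF^{-q}.
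\]
Both series converge uniformly to periodic functions, and substitution gives $\Phi F=A\Phi$. The difference of two solutions has a bounded $A$-invariant image, and so it vanishes.
\end{proof}

If $\Phi$ is injective, then so is the induced map $X/\Gamma\to W/\Gamma$. Indeed, $\Phi(u)=\Phi(u')+\gamma$ means that $\Phi(u)=\Phi(u'+\gamma)$.

\section{Surfaces and model automorphisms}\label{s:model}

Put $k=g+1\ge3$. The standard basis vectors $e_i$ of $\R^k$ are indexed by $i\in\Z/k$. We write $\|\cdot\|$ for the maximum norm and $\|\cdot\|_1$ for the sum of the absolute values of the coordinates. Define
\[
V=\Big\{x\in\R^k:\sum_i x_i=0\Big\},\qquad \Lambda=V\cap\Z^k,\qquad
H=\bigcup_{b\in\Lambda,\ i\in\Z/k}[b,b+e_i].
\]
The segment $[b,b+e_i]$ is an \emph{edge of type $i$}. Its endpoint $b$ is a \emph{black} vertex and $b+e_i$ is a \emph{white} vertex. The graph $H$ is connected, and each vertex lies on exactly one edge of each type. The quotient $H/\Lambda$ has two vertices and $k$ edges. When $k=3$, the projection of $H$ to the plane $V$ is the regular honeycomb.

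Let $\hS\subset H\times H$ be the union of all squares $I\times J$, where $I$ and $J$ are edges whose types $i$ and $j$ satisfy
\[
i+j\in\{0,1\}\pmod k.
\]
This set is invariant under translation by $\Lambda^2=\Lambda\times\Lambda$ and under exchange of the two factors. Define $S=\hS/\Lambda^2$.

\begin{lemma}\label{l:surface}
The space $S$ is a closed connected orientable surface of genus $g$. The cover $\hS$ is connected and identifies $H_1(S;\Z)$ with $\Lambda^2$.
\end{lemma}

\begin{proof}
The complex $S$ has $4$ vertices, $4k$ edges and $2k$ squares, and each edge lies on two squares. The link of a vertex is the bipartite graph on two copies of $\Z/k$ in which $i$ is joined to $-i$ and to $1-i$. This graph is the single cycle
\begin{equation}\label{eq:link}
\dots,\ i,\ -i,\ i+1,\ -i-1,\ \dots
\end{equation}
where the terms belong alternately to the two copies. Thus $S$ is a closed surface with Euler characteristic $4-2k=2-2g$.

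Let $I_i$ be the edge of type $i$ in $H/\Lambda$, oriented from black to white. The chain $\sum_j(I_{1-j}-I_{-j})\times I_j$ is a cycle in which every square has coefficient $\pm1$. Hence $S$ is orientable.

Finally, $\hS$ contains $H\times\{v\}$ and $\{v\}\times H$ for every vertex $v$, so it is connected. Therefore $H_1(S;\Z)\to\Lambda^2$ is onto. Both groups are free abelian of rank $2g$, so this is an isomorphism.
\end{proof}

Let $Z_j\subset H$ be the union of the edges of types $1-j$ and $-j$. Then $\hS$ is the union of the sets $Z_j\times J$, where $J$ is an edge and $j$ is its type. Each component of $Z_j$ is a line, which we call a \emph{zigzag}. Let $\zeta_j^s$ be the unit speed flow on $Z_j$ whose velocity is alternately $e_{1-j}$ and $-e_{-j}$. It commutes with translations by $\Lambda$, and $\zeta_j^2$ is the translation by
\[
\ell_j=e_{1-j}-e_{-j}\in\Lambda.
\]
For $x\in Z_j$, $s\ge0$ and either choice of sign,
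\begin{equation}\label{eq:slide}
\begin{gathered}
\zeta_j^{\pm s}(x)-x=\pm(\alpha e_{1-j}-\beta e_{-j}),\\
\text{where}\quad \alpha,\beta\ge0,\quad \alpha+\beta=s,\quad |\alpha-\beta|\le1 .
\end{gathered}
\end{equation}
Here $\alpha$ and $\beta$ are the times spent on edges of the two types.

Given $\bn$, define a linear map $P:\R^k\to V$ by $Pe_j=n_j\ell_j$. Note that $P(\Z^k)\subset\Lambda$. For $x\in Z_j$ and $y=b+te_j$, with $b\in\Lambda$ and $0\le t\le1$, define
\begin{equation}\label{eq:F}
F(x,y)=(y,z),\qquad z=\zeta_j^{2n_jt}(x)+Pb.
\end{equation}
The model for $F$ is the linear map
\[
A:V^2\to V^2,\qquad A(x,y)=(y,\,x+Py),
\]
which satisfies $A(\Lambda^2)=\Lambda^2$.

\begin{lemma}\label{l:homeo}
Formula \eqref{eq:F} defines a homeomorphism of $\hS$ such that $F(u+\gamma)=F(u)+A\gamma$ for all $\gamma\in\Lambda^2$. Moreover,
\begin{equation}\label{eq:error}
z-x=Py+\eps\,(e_{1-j}+e_{-j})\qquad\text{with } |\eps|\le\tfrac12 .
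\end{equation}
\end{lemma}

\begin{proof}
The map $(x,y)\mapsto(z,y)$ is a homeomorphism of each piece $Z_j\times J$. Two pieces meet only where $y$ is a vertex. There $t\in\{0,1\}$ and the formula reads $z=x+Py$, which does not depend on the piece. Replacing $\bn$ by $-\bn$ gives the inverse, so we obtain a homeomorphism of $\hS$. Its composition with the exchange of factors is $F$. Equivariance holds because $\zeta_j^s$ commutes with $\Lambda$. Equation \eqref{eq:error} follows from \eqref{eq:slide}, with $\eps=(\alpha-\beta)/2$.
\end{proof}

Let $f_\bn$ be the homeomorphism of $S$ induced by $F$. By Lemmas \ref{l:surface} and \ref{l:homeo}, its action on homology is $A_\bn=A$.

\section{Comparing stable and unstable sets}\label{s:compare}

\begin{assumption}
In Sections \ref{s:compare}--\ref{s:flat} we assume $N\ge g+3=k+2$, so that
\[
\kappa:=\frac{k}{N-1}<1 .
\]
\end{assumption}

The aim is to show that distinct stable sets of $F$ correspond to distinct stable leaves of $A$, and likewise for unstable sets. We begin with two facts about $H$ and $P$. Call $a\in\R^k$ \emph{balanced} if $\min_i a_i\le0\le\max_i a_i$. Every vector of $V$ is balanced.

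\begin{lemma}\label{l:graph}
If $y,y'\in H$, then $y-y'$ is balanced. If $y$ and $y'$ lie on disjoint edges, then $\|y-y'\|\ge1$.
\end{lemma}

\begin{proof}
Write $y=b+te_j$ and $y'=b'+t'e_{j'}$, and put $a=y-y'$. The coordinates of $a$ have sum $t-t'\in[-1,1]$. As $k\ge3$, at least one of them is an integer. If all were positive, or all negative, their sum would have absolute value greater than one. So $a$ is balanced.

Suppose that $\|a\|<1$. Then $b$ and $b'$ agree outside the coordinates $j$ and $j'$. If $j=j'$, this gives $b=b'$. Otherwise $b'-b=m(e_j-e_{j'})$ for an integer $m$, and $|t-m|=|a_j|<1$ forces $m\in\{0,1\}$. The two edges then share their black vertex if $m=0$, and their white vertex if $m=1$.
\end{proof}

\begin{lemma}\label{l:P}
If $a$ is balanced, then $\|Pa\|_1\ge2N\|a\|$.
\end{lemma}

\begin{proof}
The coefficient of $e_{-j}$ in $Pa$ is $n_{j+1}a_{j+1}-n_ja_j$. Hence $\|Pa\|_1$ is the total variation of the cyclic sequence $(n_ja_j)$. This is at least twice the difference between its maximum and its minimum. As $a$ is balanced, that difference is at least $\max_j|n_ja_j|\ge N\|a\|$.
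\end{proof}

The next lemma is the main estimate. It has no additive error, so it applies at arbitrarily small scales.

\begin{lemma}\label{l:main}
If $F(x,y)=(y,z)$ and $F(x',y')=(y',z')$, then
\begin{equation}\label{eq:main}
\|y-y'\|\le\kappa\max\{\|x-x'\|,\|z-z'\|\}.
\end{equation}
The same holds for points of $V^2$ with $A$ in place of $F$.
\end{lemma}

\begin{proof}
Put $w=z-x$ and $w'=z'-x'$. Since
\[
\|w-w'\|_1\le 2k\max\{\|x-x'\|,\|z-z'\|\},
\]
it suffices to prove that
\begin{equation}\label{eq:w}
\|w-w'\|_1\ge2(N-1)\|y-y'\|.
\end{equation}
For $A$ we have $w-w'=P(y-y')$, and Lemma \ref{l:P} applies. For $F$, choose edges $J$ and $J'$, of types $j$ and $j'$, with $(x,y)\in Z_j\times J$ and $(x',y')\in Z_{j'}\times J'$.

\smallskip
{\bf Case 1.} $J=J'$.\\
Write $y=b+te_j$ and $y'=b+t'e_j$. By \eqref{eq:slide},
\[
w-w'=(\alpha-\alpha')e_{1-j}-(\beta-\beta')e_{-j},
\]
where $\alpha+\beta=2n_jt$ and $\alpha'+\beta'=2n_jt'$. Therefore $\|w-w'\|_1\ge2n_j|t-t'|\ge2N\|y-y'\|$.

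\smallskip
{\bf Case 2.} $J$ and $J'$ are distinct and share a vertex $v$.\\
Then $j\ne j'$. Write $y=v\pm te_j$ and $y'=v\pm t'e_{j'}$ with $t,t'\in[0,1]$, where both signs are $+$ if $v$ is black and both are $-$ if $v$ is white. In either case $z=\zeta_j^{\pm2n_jt}(x)+Pv$, and similarly for $z'$. By \eqref{eq:slide},
\[
\pm(w-w')=(\alpha e_{1-j}+\beta'e_{-j'})-(\beta e_{-j}+\alpha'e_{1-j'}),
\]
where the four coefficients are non-negative, $\alpha+\beta=2n_jt$ and $\alpha'+\beta'=2n_{j'}t'$. Since $j\ne j'$, the index sets $\{1-j,-j'\}$ and $\{-j,1-j'\}$ are disjoint. There is thus no cancellation, and
\[
\|w-w'\|_1=2n_jt+2n_{j'}t'\ge2N\|y-y'\|.
\]

\smallskip
{\bf Case 3.} $J$ and $J'$ are disjoint.\\
By \eqref{eq:error}, both $\|w-Py\|_1$ and $\|w'-Py'\|_1$ are at most one. Lemmas \ref{l:graph} and \ref{l:P} give
\[
\|w-w'\|_1\ge2N\|y-y'\|-2\ge2(N-1)\|y-y'\|.\qedhere
\]
\end{proof}

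Every orbit of $F$ or of $A$ has the form $(x_m,x_{m+1})_{m\in\Z}$. For two orbits of the same map, Lemma \ref{l:main} says that the distances $D_m=\|x_m-x'_m\|$ satisfy
\begin{equation}\label{eq:D}
D_m\le\kappa\max\{D_{m-1},D_{m+1}\}\qquad(m\in\Z).
\end{equation}

\begin{lemma}\label{l:seq}
Let $(D_m)$ be a non-negative sequence satisfying \eqref{eq:D}. For each $m$, either $D_{m+q}\ge\kappa^{-q}D_m$ for all $q\ge0$, or $D_{m-q}\ge\kappa^{-q}D_m$ for all $q\ge0$.
\end{lemma}

\begin{proof}
We may assume $D_m>0$ and, by symmetry, $D_{m+1}\ge\kappa^{-1}D_m$. Then $D_{m+1}>\kappa D_m$, so \eqref{eq:D} at $m+1$ forces $D_{m+2}\ge\kappa^{-1}D_{m+1}$. Continue by induction.
\end{proof}

\begin{cor}\label{c:expand}
For $u,u'\in\hS$ and $q\ge0$,
\[
\|u-u'\|\le\kappa^q\max\big\{\|F^qu-F^qu'\|,\ \|F^{-q}u-F^{-q}u'\|\big\}.
\]
The same holds for $A$ on $V^2$. In particular, $A$ is hyperbolic.
\end{cor}

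\begin{proof}
Apply Lemma \ref{l:seq} at an index $m\in\{0,1\}$ with $D_m=\|u-u'\|$. An eigenvalue of $A$ of modulus one would give a non-zero vector with bounded orbit, which the inequality excludes.
\end{proof}

We can now apply Lemma \ref{l:franks} with $X=\hS$, $W=V^2$ and $\iota$ the orthogonal projection. Let $\Phi:\hS\to V^2$ be the resulting map, which is a lift of $\phi_\bn$. As $\hS$ lies at bounded distance from $V^2$, there is $R$ such that $\|\Phi(u)-u\|\le R$ on $\hS$. Consequently
\begin{equation}\label{eq:shadow}
\|A^q\Phi(u)-F^q(u)\|\le R\qquad(u\in\hS,\ q\in\Z).
\end{equation}
The following statement is the analogue here of the uniqueness of leaves in \cite[Section 5]{HP}.

\begin{prop}\label{p:leaves}
Let $u,u'\in\hS$, and let $(D_m)$ be the sequence of distances between their orbits. If $\Phi(u)$ and $\Phi(u')$ lie on the same stable leaf of $A$, then $D_{m+1}\le\kappa D_m$ for all $m\in\Z$. If they lie on the same unstable leaf, then $D_m\le\kappa D_{m+1}$ for all $m\in\Z$.
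\end{prop}

\begin{proof}
In the first case, \eqref{eq:shadow} shows that $D_m$ is bounded as $m\to+\infty$. If $D_{m+1}>0$, the first alternative of Lemma \ref{l:seq} therefore fails at $m+1$, and the second gives $D_{m+1}\le\kappa D_m$. If $D_{m+1}=0$ there is nothing to prove. The unstable case is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:embed}]
Hyperbolicity was shown in Corollary \ref{c:expand}. If $\Phi(u)=\Phi(u')$, both parts of Proposition \ref{p:leaves} apply and give $D_m\le\kappa^2D_m$ for all $m$. Hence $u=u'$. So $\Phi$ is injective, and therefore so is $\phi_\bn$.
\end{proof}

\section{H\"older regularity}\label{s:holder}

\begin{lemma}\label{l:lip}
There is $C_g\ge3$, depending only on $g$, such that $F^{\pm1}$ and $A^{\pm1}$ are Lipschitz with constant $K=C_g\max_jn_j$.
\end{lemma}

\begin{proof}
The maps $A^{\pm1}$, and the restrictions of $F^{\pm1}$ to each square, have Lipschitz constant at most $1+2\max_jn_j$. The polyhedron $\hS$ is connected and has compact quotient under a group of translations. Its path metric is therefore bounded by a constant multiple of the ambient distance. This constant depends only on $g$, because $\hS$ does not depend on $\bn$.
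\end{proof}

\begin{proof}[Proof of Proposition \ref{p:holder}]
Define $\theta_0>0$ by $K^{-\theta_0}=\kappa$. For distinct $u,u'\in\hS$, put $\delta=\|u-u'\|$ and $\delta'=\|\Phi(u)-\Phi(u')\|$.

Suppose that $\delta\le1$, and choose $q\ge0$ with $K^{-q-1}<\delta\le K^{-q}$. Then $\|F^{\pm q}u-F^{\pm q}u'\|\le1$. By \eqref{eq:shadow}, the images of $\Phi(u)$ and $\Phi(u')$ under $A^{\pm q}$ are within $1+2R$ of each other. Corollary \ref{c:expand} for $A$ gives
\[
\delta'\le(1+2R)\kappa^q\le(1+2R)(K\delta)^{\theta_0}.
\]
Exchanging the roles of $F$ and $A$ gives $\delta\le(1+2R)(K\delta')^{\theta_0}$ whenever $\delta'\le1$. By equivariance and compactness, $\phi_\bn$ is $\theta_0$-bi-H\"older. If $\max_jn_j\le2N$, then
\[
\theta_0\ge\frac{\log((N-1)/k)}{\log(2C_gN)},
\]
and the right side tends to one as $N\to\infty$.
\end{proof}

\section{Local flatness}\label{s:flat}

In this section $g=2$, so $V$ is a plane. We extend $F$ to all of $V^2$ while keeping the main estimate. The Franks map then extends to a homeomorphism of $\T^4$, and local flatness becomes a question about a polyhedron.

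By Lemma \ref{l:graph}, no two points of $H$ differ by a non-zero multiple of $(1,1,1)$. We may thus identify $H$ with its orthogonal projection to $V$, and $\hS$ with a subset of $V^2$. Let $v_i$ be the projection of $e_i$, and let $|\cdot|$ be the Euclidean norm. Put $\eta_j=v_{1-j}+v_{-j}$. This vector is perpendicular to $\ell_j$, and $|\eta_j|=|\ell_j|/\sqrt3$. The letter $C$ denotes constants which do not depend on $\bn$.

Under this identification, the restriction of $P$ to the original graph becomes a map $p:H\to V$ given by $p(b+tv_j)=Pb+tn_j\ell_j$.

\begin{lemma}\label{l:extp}
The map $p$ extends to a homeomorphism of $V$ such that $p(y+b)=p(y)+Pb$ for $b\in\Lambda$, and $p^{-1}$ has Lipschitz constant at most $C/N$.
\end{lemma}

\begin{proof}
The three vectors $\ell_j$ make angles of $120^\circ$ with each other. Hence $p$ maps $H$ homeomorphically onto the $1$-skeleton of the tiling of $V$ by translates of the equiangular hexagon with sides $\pm n_j\ell_j$. Cut each face of $H$ into three rhombi, periodically, and cut the image hexagons into the corresponding parallelograms. Extend $p$ affinely over each rhombus. On a parallelogram, the linear part of $p^{-1}$ sends $\ell_i$ to $v_i/n_i$ and $\ell_j$ to $v_j/n_j$ for some $i\ne j$. Its norm is therefore at most $C/N$.
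\end{proof}

\begin{lemma}\label{l:extflow}
Each $\zeta_j$ extends to a flow on $V$ commuting with $\Lambda$, of the form
\[
\zeta_j^{2s}(x)=x+s\ell_j+\eps_j(x,s)\eta_j .
\]
The function $\eps_j$ is $C$-Lipschitz in $x$, is $1$-Lipschitz in $s$, and vanishes for $s\in\Z$. The flow permutes the lines parallel to $\eta_j$ and preserves their orientation.
\end{lemma}

\begin{proof}
Use coordinates $s\ell_j+h\eta_j$ on $V$. The zigzags of $Z_j$ are disjoint graphs of $1$-periodic functions $h(s)$ with slopes $\pm1$, and they are permuted by $\Lambda$. Fill the strip between two consecutive graphs by the graphs of their convex combinations. The resulting foliation is bi-Lipschitz equivalent to a foliation by parallel lines, and its leaves are graphs of $1$-periodic $1$-Lipschitz functions. Flow along these leaves so that $s$ increases at rate $1/2$.
\end{proof}

\begin{prop}\label{p:extend}
For large $N$, the map $F$ extends to a homeomorphism $\bar F(x,y)=(y,z)$ of $V^2$ such that $\bar F(u+\gamma)=\bar F(u)+A\gamma$ for $\gamma\in\Lambda^2$, and
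\begin{equation}\label{eq:mainbar}
|y-y'|\le\frac CN\max\{|x-x'|,|z-z'|\}.
\end{equation}
\end{prop}

\begin{proof}
For an edge $J=[b,b+v_j]$, put $d(s)=\min\{s,\,n_j-s,\,1/2\}$ and
\[
Q_J=\{Pb+s\ell_j+h\eta_j:\ 0\le s\le n_j,\ |h|\le2d(s)\}.
\]
This convex polygon lies within distance one of the edge $p(J)$. At each endpoint it lies in a cone about $p(J)$ of half-angle $\arctan(2/\sqrt3)<60^\circ$. By Lemma \ref{l:extp}, disjoint edges of $p(H)$ are far apart when $N$ is large. So distinct polygons $Q_J$ meet only at vertices of $p(H)$.

For $x\in V$, let $G_x:V\to V$ be the identity outside the interiors of these polygons. In the interior of $Q_J$, using the coordinates $(s,h)$ above, define
\[
G_x(w)=w+\psi\,\eta_j,\qquad \psi=\Big(1-\frac{|h|}{2d(s)}\Big)\eps_j(x,s).
\]
We have $|\eps_j(x,s)|\le\dist(s,\Z)\le d(s)$. It follows that $\psi$ extends continuously by zero to $\partial Q_J$, and that $|\partial_h\psi|\le1/2$ and $|\partial_s\psi|\le2$ almost everywhere. Thus $G_x$ restricts to a $C$-bi-Lipschitz homeomorphism of each $Q_J$, and is a $C$-bi-Lipschitz homeomorphism of $V$. Moreover $|G_x(w)-G_{x'}(w)|\le C|x-x'|$. Set
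\[
\bar F(x,y)=(y,z),\qquad z=x+G_x(p(y)).
\]
This map is continuous and has the stated equivariance. It agrees with $F$ on $\hS$, where $h=0$ and $s=n_jt$.

For fixed $y$, the map $x\mapsto z-p(y)$ has the form $x\mapsto x+c\,\eps_j(x,s)\eta_j$ with $j$, $s$ and $c\in[0,1]$ fixed. On each line parallel to $\eta_j$ it is a convex combination of the identity and an increasing homeomorphism, and so it is a bijection. Hence $\bar F$ is a continuous bijection of $V^2$, and a homeomorphism by invariance of domain.

Finally,
\begin{align*}
|p(y)-p(y')|&\le C\,|G_x(p(y))-G_x(p(y'))|\\
&\le C\,|(z-x)-(z'-x')|+C\,|x-x'| .
\end{align*}
Together with Lemma \ref{l:extp}, this gives \eqref{eq:mainbar}.
\end{proof}

\begin{lemma}\label{l:unknot}
The polyhedral surface $\hS\subset V^2$ is locally flat.
\end{lemma}

\begin{proof}
A polyhedral surface in $\R^4$ is locally flat away from its vertices, and it is locally flat at a vertex whose link is unknotted. At a vertex of $\hS$, regard the sphere of directions as the join of the circles of directions in the two copies of $V$. The middle torus of the join splits the sphere into two solid tori.

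The link of $\hS$ is the hexagon \eqref{eq:link}, which has three equally spaced vertices on each circle. The two half-edges at one of these vertices are radii of a meridian disc of the corresponding solid torus, and they make an angle of $120^\circ$. Push them across this sector to the middle torus. The six sectors meet only at midpoints of edges of the hexagon, so this is an isotopy. By \eqref{eq:link}, the resulting simple closed curve on the torus goes once around each circle. A torus knot of type $(\pm1,\pm1)$ is trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flat}]
Take $N$ so large that $C/N<1$ in \eqref{eq:mainbar}. Apply Lemma \ref{l:franks} to $\bar F$ to obtain $\bar\Phi:V^2\to V^2$. By uniqueness, $\bar\Phi$ restricts to $\Phi$ on $\hS$. The proof of injectivity in Section \ref{s:compare} used only \eqref{eq:D} and \eqref{eq:shadow}, and both hold for $\bar F$ with suitable constants. So $\bar\Phi$ induces a continuous injection of $\T^4$ into itself, which is a homeomorphism by invariance of domain. This homeomorphism takes the locally flat surface $\hS/\Lambda^2$ to $\phi_\bn(S)$.
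\end{proof}

\appendix

\section{Irreducibility of the models}

\begin{proof}[Proof of Proposition \ref{p:irred}]
In the basis $e_1-e_0$, $e_2-e_0$ of $\Lambda$,
\[
P|_V=\begin{pmatrix}-n_0&-n_0-n_2\\-n_1&n_2\end{pmatrix}.
\]
For $\bn=(5,5,6)$ this gives \eqref{eq:matrix}. For $\bn=(N,N,N+1)$, the eigenvalues $\nu_1,\nu_2$ of $P|_V$ are the roots of $\nu^2-\nu-(3N^2+2N)$. When $N$ is odd, the discriminant $12N^2+8N+1$ is congruent to $5$ modulo $8$, so it is not a square. Thus $\nu_1$ and $\nu_2$ are real, irrational and Galois conjugate. Their sum is one, so $|\nu_1|\ne|\nu_2|$.

The eigenvalues of $A$ are the solutions of $\mu-\mu^{-1}=\nu_i$. Write them as $\mu_i$ and $-\mu_i^{-1}$ with $|\mu_i|>1$. They are real, and $|\mu_1|\ne|\mu_2|$.

Suppose that the characteristic polynomial of $A^m$ is reducible. After doubling $m$, assume that $m$ is even. There is a monic integer factor of degree one or two with constant term $\pm1$. Comparing moduli, its roots must be $\mu_i^m$ and $\mu_i^{-m}$ for one value of $i$. Now $\mu_i^m+\mu_i^{-m}=T(\nu_i)$ for an integer polynomial $T$ which does not depend on $i$. This number is rational for one value of $i$, so Galois conjugation gives $T(\nu_1)=T(\nu_2)$. That contradicts $|\mu_1|\ne|\mu_2|$.
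\end{proof}

\section{On orientable foliations}

\begin{proof}[Proof of Proposition \ref{p:orient}]
Since $k=g+1$ is even, the linear form $\chi(x)=\sum_{i\in\Z/k}(-1)^ix_i$ is well defined. Consider the map
\[
\hS\to\R^2,\qquad (x,y)\mapsto(\chi(x),\chi(y)).
\]
It is an isometry on each square. If two squares share an edge, the types of their sides transverse to that edge differ by one. Their images therefore lie on opposite sides of the image of the edge. So the map is a local homeomorphism away from the vertices. Deck transformations change it by translations. It thus defines a translation structure on $S$, with four cone points of angle $k\pi$.

We have $\chi(e_{1-j}+e_{-j})=0$ and $\chi(\ell_j)=-2(-1)^j$. By \eqref{eq:error}, it follows that $\chi(z)=\chi(x)-2N\chi(y)$. Hence $f_\bn$ is affine for this structure, with derivative
\[
\begin{pmatrix}0&1\\1&-2N\end{pmatrix}.
\]
The derivative of $f_\bn^2$ has eigenvalues $(N+\sqrt{N^2+1})^{\pm2}$. Its two eigendirections define orientable measured foliations of $S$, and $f_\bn^2$ is pseudo-Anosov with these as its invariant foliations.
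\end{proof}

\end{document}
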